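\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\db}{\bar\partial}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\title{The classification of minimal surfaces\\ with the area growth of two planes}
\author{Claude}
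\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a connected minimal surface properly immersed in $\R^3$ whose density at infinity is less than three is a plane, a catenoid or a singly periodic Scherk surface. Nothing is assumed about its topology, curvature or symmetries. This proves the Scherk uniqueness conjecture of Meeks, which Meeks and Wolf had established for surfaces with an infinite symmetry group. It follows that catenoids and Scherk surfaces are the only local models, at points of almost maximal curvature, for constant mean curvature surfaces whose area ratios stay below three.
\end{abstract}

\section{Introduction.}

In this paper we classify the non-flat minimal surfaces in $\R^3$ of least area growth. The chord arc bounds of Colding and Minicozzi~\cite{cm} and of Meeks and Tinaglia~\cite{mt1}, and their global applications~\cite{mt2}, rest on knowing what an embedded constant mean curvature \emph{disk} looks like where its curvature is large. The model is the helicoid~\cite{mr}. If the topology is arbitrary and the area is controlled instead, the models are minimal surfaces with quadratic area growth, possibly of infinite genus. The first question about them is in how many ways two sheets can be joined.

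We write points of $\R^3$ as $X=(x,z)$ with $x=(x_1,x_2)$. The open ball with center $p$ and radius $R$ is $\B(p,R)$, the open intrinsic ball in a surface $\Sigma$ is $B_\Sigma(p,R)$, and $D(x,R)$ is the open disk in $\R^2$. We omit the center when it is the origin, and for $p=(x,z)$ we let $D(p,R)=D(x,R)$.

\begin{definition}
The \emph{density at infinity} of a properly immersed minimal surface $M\subset\R^3$ is
\[
\Theta(M)=\lim_{R\to\infty}\frac{\Area(M\cap\B(R))}{\pi R^2}.
\]
A \emph{Scherk surface} is the image under a similarity of one of the singly periodic minimal surfaces
\begin{equation}\label{scherk}
\cos^2\theta\,\cosh\frac{x_1}{\cos\theta}-\sin^2\theta\,\cosh\frac{z}{\sin\theta}=\cos x_2,\qquad \theta\in(0,\tfrac\pi2).
\end{equation}
\end{definition}

The limit exists by the monotonicity formula. It equals $2$ for catenoids and Scherk surfaces. Our main theorem says that there are no other examples.

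\begin{theorem}[Scherk uniqueness]\label{main}
Let $M$ be a connected, properly immersed minimal surface in $\R^3$ with $\Theta(M)<3$. Then $M$ is a plane, a catenoid or a Scherk surface.
\end{theorem}

In particular, the Scherk surfaces are the only minimal desingularizations of two intersecting planes. The constant $3$ is sharp, as the Costa surface shows.

Theorem~\ref{main} was conjectured by Meeks; see~\cite{mw,mp}. Schoen~\cite{sc} proved it for surfaces of finite total curvature, and Meeks and Wolf~\cite{mw} proved it for surfaces with an infinite symmetry group. Related classifications, which assume finite topology in a quotient, are due to P\'erez and Traizet~\cite{pt} and Traizet~\cite{tr}. To our knowledge, even the uniqueness of the tangent cone at infinity was known only under additional hypotheses; see Gallagher~\cite{ga}. Recent results on surfaces that blow down to a multiple plane are surveyed in~\cite{cm2}.

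Our proof does not use these classifications. It follows the broad plan proposed in~\cite{mw}: control the tangent cones, find planes of symmetry, and classify the symmetric surfaces. Since we have no asymptotic expansion with which to start Alexandrov reflection, we study the midpoints of the vertical chords of a region bounded by $M$. They satisfy a Caccioppoli inequality with no error term, whatever the topology of $M$, and we show that they lie in a plane. A maximum principle for a pair of bounded harmonic functions then identifies the Scherk surfaces, and potential theory identifies the catenoid.

Several ideas are borrowed. Lemma~\ref{mid} is a localized, infinitesimal form of Brock's continuous Steiner symmetrization~\cite{br}. Lemma~\ref{loj} plays the role of an epiperimetric inequality at infinity, as in~\cite{esv}, and Corollary~\ref{three} is a growth lemma of the kind used by Simon~\cite{si}. Section~\ref{double} uses Traizet's correspondence~\cite{tr} between minimal bigraphs and solutions of an overdetermined problem.

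\section{Proof of Theorem~\ref{main}.}

We first state the known results that we use. Throughout, $C$ denotes a positive constant that may change from line to line.

\begin{theorem}\label{gmt}
Let $\Sigma_n$ be stationary integral $2$-varifolds in $\R^3$ with locally uniformly bounded mass.
\begin{enumerate}[1.]
\item {\rm(Allard~\cite{al})} A subsequence converges to a stationary integral varifold $\Sigma$, and the supports converge locally in the Hausdorff sense. Near a point where $\Sigma$ has density one, it is smooth and the convergence is smooth with multiplicity one.
\item {\rm(White~\cite{wh})} If each $\Sigma_n$ is a cycle mod $2$, then so is $\Sigma$.
\item {\rm(Allard and Almgren~\cite{aa})} If $\Sigma$ is a cone, its link is a finite union of geodesic arcs with integer multiplicities. At each vertex, the outgoing unit tangents, counted with multiplicity, add up to zero.
\end{enumerate}
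\end{theorem}

\begin{lemma}[Bojarski~\cite{bo}]\label{boj}
If $D_i\subset\R^2$ are disjoint disks of radii $r_i$ and $a_i\ge0$, then
$\int\big(\sum a_i\mathbf 1_{4D_i}\big)^2\le C\sum a_i^2r_i^2$.
\end{lemma}

\begin{lemma}[P\'olya peaks~\cite{ed}]\label{polya}
Let $N(r)$ be continuous, nondecreasing and unbounded, with finite order $\lambda=\limsup_{r\to\infty}\log N(r)/\log r$. Then there are $R_n\to\infty$ with $\limsup_n N(tR_n)/N(R_n)\le t^\lambda$ for all $t>0$.
\end{lemma}

The next lemma is a planar version of Allard's strong constancy lemma~\cite{al2}.

\begin{lemma}\label{const}
Let $f_n,g_n,g_n'$ be integrable on a bounded domain in $\C$, with $\db f_n=\partial g_n+\db g_n'$. Suppose that $\int|f_n|^{1/2}$ is bounded and that $g_n,g_n'\to0$ in $L^1$. Then a subsequence of $f_n$ converges to a holomorphic function, both locally in measure and as distributions.
\end{lemma}

\begin{proof}
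Let $b_n$ be the Beurling transform of $g_n$. Then $h_n=f_n-g_n'-b_n$ is holomorphic. We have $b_n\to0$ as distributions, and also in $L^{1/2}$ by the weak type $(1,1)$ inequality. Hence the subharmonic functions $|h_n|^{1/2}$ are bounded in $L^1$, and $\{h_n\}$ is a normal family.
\end{proof}

\subsection{Limits of rescalings of $M$.}

For the rest of Section~2, $M$ satisfies the hypotheses of Theorem~\ref{main} and is not a plane.

Consider a nonzero stationary integral cone that is a cycle mod $2$ and has density less than $3$. At a vertex of its link, the number of arcs counted with multiplicity is even and less than $6$. Two or four unit vectors in a plane that add up to zero come in opposite pairs. So the cone consists of one plane, or of two planes that may coincide.

Applying this to a tangent cone at infinity gives $\Theta(M)=2$. Let $\nu$ be a unit normal, and set
\[
d(p,r)=2-\frac{\Area(M\cap\B(p,r))}{\pi r^2}.
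\]
The monotonicity formula reads
\begin{equation}\label{mono}
\pi\big(d(p,r)-d(p,s)\big)=\int_{M\cap(\B(p,s)-\B(p,r))}\frac{\langle X-p,\nu\rangle^2}{|X-p|^4},\qquad r<s.
\end{equation}
Since $M$ is analytic and not flat, $d(p,r)$ is positive and decreases to $0$. Thus $M$ has no double points. We fix a component $W$ of $\R^3-M$ and let $\nu$ point out of $W$.

A \emph{copy} of $M$ is the image of the pair $(M,W)$ under a similarity. Let $\cM$ be the closure of the set of copies, for varifold convergence of the surfaces and $L^1_{\rm loc}$ convergence of the regions. It is compact and invariant under similarities, and we fix a rotation invariant metric on it. We use the letters $W$ and $\nu$ for all elements of $\cM$.

\begin{lemma}\label{limits}
Each $\Sigma\in\cM$ is one of the following:
\begin{enumerate}[1.]
\item the empty set, a plane, or two disjoint planes;
\item a connected, non-flat, properly embedded minimal surface with multiplicity one;
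\item two planes through a common point, possibly equal. In this case we call $\Sigma$ \emph{singular}.
\end{enumerate}
\end{lemma}

\begin{proof}
The area ratios of $\Sigma$ are at most $2$, and by the discussion of cones its density at each point of its support is $1$ or $2$. If it is $2$ somewhere, then $\Sigma$ is a cone. Otherwise $\Sigma$ is smooth. If it is disconnected, each component has density one at infinity and is a plane.
\end{proof}

\subsection{All singular limits have the same angle.}

Fix a smooth function $\psi\ge0$ supported in $(1,2)$ with $\int_{\R^3}\psi(|X|)|X|^{-3}=1$, and let
\[
\kappa(p,r)=\int_W\psi(|X-p|/r)\,|X-p|^{-3}\,dX\in[0,1].
\]
The divergence theorem gives $r\partial_r\kappa=-\int_M\psi(|X-p|/r)\langle X-p,\nu\rangle|X-p|^{-3}$. By \eqref{mono},
\begin{equation}\label{kap}
|r\partial_r\kappa(p,r)|\le C\sqrt{d(p,r)}.
\end{equation}

\begin{lemma}\label{loj}
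Given $\alpha\in(0,\frac12)$, there are $\ve_\alpha,C_\alpha>0$ such that if $d(p,r)\le\ve_\alpha$ and $\kappa(p,r)\in[\alpha,1-\alpha]$, then
$d(p,4r)\le C_\alpha\big(d(p,r)-d(p,4r)\big)$.
\end{lemma}

\begin{proof}
Otherwise there are copies $M_n$ with $d(0,1)\to0$ and $\kappa(0,1)\in[\alpha,1-\alpha]$, for which $d_n=d(0,4)$ and $\ve_n^2=d(0,1)-d(0,4)$ satisfy $\ve_n^2=o(d_n)$. By Lemma~\ref{limits} we may assume that $M_n$ converges to two distinct planes through the origin. Let $2\theta_0\le\pi/2$ be their angle. Put $s_n=\ve_n\sqrt{d_n}$, so that $s_n\le\ve_n$, $\ve_n^2=o(s_n)$ and $s_n=o(d_n)$.

Let $J=\langle X,\nu\rangle$. By \eqref{mono}, the coarea formula and the weak type inequality for the maximal function on $\R$, there is a radius in $[2,3]$ with the following properties, which we state after scaling it to $1$. The surface $M_n$ meets $\Sp$ transversely in a curve $\Gamma$, and
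\begin{equation}\label{slice}
\int_\Gamma J^2\le C\ve_n^2,\qquad \int_{M_n\cap\{||X|-1|<t\}}J^2\le C\ve_n^2\,t\quad\text{for }0<t\le\tfrac14 .
\end{equation}
We will show that $\Gamma$ has length at least $4\pi-Cs_n$. Since $2\Area(M_n\cap\B(1))=\int_\Gamma\sqrt{1-J^2}$, this gives the contradiction $d_n\le Cs_n$.

Let $A$ be the second fundamental form. Recall that $\Delta J+|A|^2J=0$ and $\sqrt2\,|\nabla J|=|A||X^\top|$. Interior estimates give $|A|+|J|\le C\ve_n$ on compact subsets of $\{\frac34<|X|<\frac54\}$ that avoid the common line of the limit planes.

We next follow $\Gamma$ towards that line. Fix $\eta,t_0>0$, small depending on $\theta_0$. For $P\in\Sp$ and $t\le t_0$, call $(P,t)$ a \emph{crossing} if $(M_n-P)/t$ is $\eta$-close to two planes that meet along $\R P$ at an angle of at least $\theta_0$. By Theorem~\ref{gmt}, at a crossing the set $\Gamma\cap\{t/4\le|X-P|\le2t\}$ consists of four disjoint, almost straight arcs. Near them, $M_n$ is a graph on the scale $t$ over one of the two planes, and its normal is within $\theta_0/10$ of the normal of that plane. Interior estimates and \eqref{slice} give
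\begin{equation}\label{curv}
|A|+|k_g|\le C\ve_nt^{-3/2}
\end{equation}
on these arcs, where $k_g$ is the geodesic curvature of $\Gamma$ in $\Sp$.

Let $P_0\in\Sp$ lie on both limit planes, and let $t_i=2^{-i}t_0$. We claim that for large $n$ there are crossings $(P_i,t_i)$ with $|P_{i+1}-P_i|\le t_i/100$, up to the first index with $t_i<s_n$. Clearly $(P_0,t_0)$ is a crossing. Suppose that they have been found for $i\le k$, and that $t_k\ge s_n$. Their arcs join to form four curves, along which $\nu$ changes by at most $C\ve_n\sum_{i\le k} t_i^{-1/2}=o(1)$. So the planes of the $k$-th crossing make an angle of at least $\frac32\theta_0$.

If $t_k\to0$, then by \eqref{slice} and $\ve_n^2=o(t_k)$, the normal of any limit of $(M_n-P_k)/t_k$ is orthogonal to $\lim P_k$. By Lemma~\ref{limits} the limit consists of planes parallel to this direction. If $t_k$ stays bounded below, the limit is a rescaling of the original pair of planes. In both cases it is $\eta$-close to the planes of the $k$-th crossing. Choosing $P_{k+1}$ at its line of intersection, we get the next crossing for all large $n$, uniformly in $k$. This proves the claim.

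Do this for both choices of $P_0$, and call the last centers $P^+$ and $P^-$. We obtain four disjoint arcs $\Gamma_j\subset\Gamma$, each with one end within $Cs_n$ of $P^+$ and the other within $Cs_n$ of $P^-$. Choose $m_j\in\Gamma_j$ converging to the midpoint of the limit semicircle. Let $\tau_j$ be the unit tangent at $m_j$ pointing towards $P^+$, and let $n_j=m_j\times\tau_j$. Along $\Gamma_j$ the function $y=\langle X,n_j\rangle$ satisfies $|y''+y|\le|k_g|$, and $y=y'=0$ at $m_j$. By \eqref{curv}, $|y|\le C\ve_n(1+\sum t_i^{1/2})$ at both ends. Hence $|\langle P^\pm,n_j\rangle|\le C\ve_n$ for all $j$. The limit planes are distinct, so
\begin{equation}\label{anti}
|P^++P^-|\le C\ve_n .
\end{equation}

Now apply the first variation formula to $\phi(|X|)\chi(X/|X|)\,e\times X$. Here $e$ is a unit vector, $\phi\ge0$ is a fixed bump function supported near $1$, and $\chi$ is a fixed cutoff function on a small cap, equal to $1$ near $P^+$. The term containing $\phi'$ is bounded by $C\int|J|\le C\ve_n$. On the support of $\phi\nabla\chi$, the four sheets of $M_n$ are $C\ve_n$-close in $C^1$ to the planes $n_j^\perp$. So the other term equals $\sum_j\langle e,n_j\rangle\int\phi(\rho)\rho\,d\rho+O(\ve_n)$. Therefore $|\sum n_j|\le C\ve_n$.

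The function $G=\sum_j\dist_{\Sp}(\cdot,m_j)$ is smooth near $P^+$, where its gradient is $\sum n_j\times P^++O(\ve_n)=O(\ve_n)$. Using \eqref{anti},
\[
\operatorname{Length}(\Gamma)+Cs_n\ge G(P^+)+G(P^-)=4\pi+G(P^+)-G(-P^-)\ge4\pi-C\ve_n^2 .\qedhere
\]
\end{proof}

\begin{proposition}\label{angle}
After possibly replacing $W$ by the other component of $\R^3-M$, there is $\theta\in[0,\frac\pi2)$ such that every singular element of $\cM$ is congruent to
\[
\cC=\{z=x_1\tan\theta\}+\{z=-x_1\tan\theta\},\quad\text{with region }\{|z|<|x_1|\tan\theta\}.
\]
\end{proposition}

\begin{proof}
Suppose that $d(p,r)\le\ve_\alpha$. On any interval of scales in $[r,\infty)$ where $\kappa(p,\cdot)\in[\alpha,1-\alpha]$, Lemma~\ref{loj} makes $d$ decay geometrically. By \eqref{kap}, $\kappa$ varies there by at most $C'_\alpha\sqrt{d(p,r)}$. So the oscillation of $\kappa(p,\cdot)$ on $[r,\infty)$ is at most $2\alpha+C_\alpha'\sqrt{d(p,r)}$.

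As $\alpha$ is arbitrary, $\kappa_\infty=\lim_{r\to\infty}\kappa(p,r)$ exists. It does not depend on $p$, and $\kappa(p_n,r_n)\to\kappa_\infty$ whenever $d(p_n,r_n)\to0$. Thus the region of every singular element fills the fraction $\kappa_\infty$ of space. That region is a pair of opposite wedges if the planes are distinct, and is $\emptyset$ or $\R^3$ if they coincide. We arrange that $\kappa_\infty<1$ and set $\theta=\pi\kappa_\infty/2$.
\end{proof}

\subsection{An inequality for the midpoints of chords.}

Let $\Sigma\in\cM$ be smooth and non-flat. A cylinder $Z=D\times I$, with $D$ a disk and $I$ a bounded open interval, is \emph{admissible} if $\ov W$ does not meet $\ov D\times\partial I$. By analyticity, each vertical line meets $\Sigma\cap Z$ in finitely many points. Let $\Gamma\subset D$ be the projection of the set of points of $\Sigma\cap Z$ where $\nu_3=0$. It has measure zero.

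Over a small neighborhood of a point $x\in D-\Gamma$, the surface $\Sigma\cap Z$ consists of an even number $\ell(x)$ of minimal graphs $u_1<\dots<u_\ell$. The part of $W\cap Z$ over $x$ is the union of the intervals $(u_{2i-1}(x),u_{2i}(x))$, which we call the \emph{chords} over $x$.

\begin{definition}
Let $F(p)=p/\sqrt{1+|p|^2}$. For a chord $(a,b)$, set
\[
c=\tfrac12(a+b),\qquad V=F(\nabla a)+F(\nabla b).
\]
A sum without an index runs over the chords above $x$. We let $v(x)=\big(\sum|V|^2\big)^{1/2}$.
\end{definition}

The minimal surface equation gives $\Div V=0$. Since $F$ is odd and is the gradient of a convex function with Hessian at most the identity,
\begin{equation}\label{coerc}
\langle V,\nabla c\rangle\ge\tfrac12|V|^2 .
\end{equation}
Also, $|\nabla c|\le C|V|$ where the slopes of $a$ and $b$ are bounded.

If $V=0$ along an open family of chords, then $c$ is locally constant. By analytic continuation, $\Sigma$ and $W$ are then invariant under reflection in $\{z=c\}$. We will use this remark several times.

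\begin{lemma}[Midpoint inequality]\label{mid}
Let $\phi\in C_c^\infty(D)$ be nonnegative and let $f\colon\R\to\R$ be Lipschitz and nondecreasing. Then
\[
\int_D\sum\big\langle V,\nabla(\phi f(c))\big\rangle\,dx\le0 .
\]
\end{lemma}

\begin{proof}
Let $G=\sum\phi f(c)V$. The projection of $\Sigma\cap\ov Z$ is a subanalytic map with finite fibers, so $\ell$ and $G$ are bounded. Off $\Gamma$, the field $G$ is locally Lipschitz, and its divergence is the integrand above. This is integrable because $\Sigma\cap Z$ has finite area. We compute the jump of $G$ across $\Gamma$.

By analytic cell decomposition~\cite{dm}, all but finitely many points $x_0\in\Gamma$ have a neighborhood in which $\Gamma$ is an analytic arc and the part of $\Sigma\cap Z$ over $\Gamma$ is a finite disjoint union of analytic graphs over this arc. Choose coordinates $(y,s)$ near $x_0$ with $\Gamma=\{s=0\}$. Let $n$ be the unit normal at $x_0$ pointing into $\{s>0\}$.

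Let $p$ be a point over $x_0$ with $\nu_3(p)=0$. Near $p$ the surface is a graph $s=g(y,z)$ with $dg(p)=0$. The function $g$ vanishes exactly on a curve $z=z_0(y)$. Off that curve $g_z\ne0$, because all points with $\nu_3=0$ lie over $\Gamma$. So the curve divides the surface into two halves, and each is a graph $z=u(x)$ over one side of $\Gamma$. On each half, $\langle F(\nabla u),n\rangle$ tends to the sign of $g_z$ as $x\to x_0$.

If the halves lie over opposite sides, the two limits agree. We call such points, and also the points with $\nu_3\ne0$, \emph{simple}. Otherwise $p$ is a \emph{fold}. For a fold over $\{s>0\}$, the limit is $-1$ on the lower half and $+1$ on the upper half.

Thus $G$ has one-sided limits $G_\pm$ at $x_0$. To compute $\langle G_+,n\rangle$, list in increasing order the heights of the simple points once and the heights of the folds over $\{s>0\}$ twice, and pair consecutive entries into chords. Each entry carries its limit of $\langle F(\nabla u),n\rangle$, a number in $[-1,1]$. Let $g_0$ be the result of the same computation for the list of simple points alone.

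Now insert the folds one at a time. If a fold at height $m$ lies outside all present chords, it contributes $\phi f(m)(-1+1)=0$. If it lies in a chord $(a,b)$, whose ends carry the numbers $\sigma_a,\sigma_b$, it splits this chord into two with midpoints $c_1<c<c_2$. The sum then changes by $\phi$ times
\[
\big(f(c_1)-f(c)\big)\sigma_a+\big(f(c_2)-f(c)\big)\sigma_b+f(c_2)-f(c_1)\ \ge\ 0 .
\]
Hence $\langle G_+,n\rangle\ge g_0$. In the same way, $\langle G_-,-n\rangle\ge-g_0$. So $\langle G_+-G_-,n\rangle\ge0$.

Finitely many points do not affect the distributional divergence of a bounded field. Therefore $\int_{D-\Gamma}\Div G=-\int_\Gamma\langle G_+-G_-,n\rangle\le0$.
\end{proof}

Taking $f=\pm1$, and then $f(c)=c-t$ with $\phi^2$ in place of $\phi$, we get for every $t\in\R$
\begin{equation}\label{cacc}
\Div\sum V=0\ \text{ in }D,\qquad \int\phi^2v^2\le16\int|\nabla\phi|^2\sum|c-t|^2 .
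\end{equation}
We also record the first variation formula for horizontal vector fields:
\begin{equation}\label{stress}
\Div\sum_{j=1}^\ell T(\nabla u_j)=0\ \text{ in }D,\qquad T(p)=\frac{(1+|p|^2)I-p\otimes p}{\sqrt{1+|p|^2}} .
\end{equation}

\subsection{The largest scale at which $M$ is not close to the model.}

Let $\cK$ be the set of rotations of $\cC$ about the $z$-axis. For $\Sigma\in\cM$, let $\omega(p,s)$ be the distance from $(\Sigma-p)/s$ to $\cK$. For $p=(x_p,z_p)$, set
\[
Z(p,s)=D(p,s)\times\{|z-z_p|<(1+\tan\theta)s\}.
\]
A point is \emph{steep} if $|\nu_3|\le\frac12\cos\theta$ there. By compactness we can fix $\delta>0$ such that $\omega(p,s)\le\delta$ implies the following.
\begin{enumerate}[P1.]
\item $\ov W\cap\ov{Z(p,2s)}\subset\{|z-z_p|\le|x-x_p|\tan\theta+s/2\}$.
\item If $\Sigma$ is smooth, $|x-x_p|=s$, and no steep point of $\Sigma\cap Z(p,2s)$ lies over $D(x,s/2)$, then $\ell=2$ on this disk.
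\item If $\Sigma$ is a union of planes, then there are two of them counted with multiplicity, neither is steep, and $W$ lies between them.
\end{enumerate}
For P2, note that $\ell$ is constant on the disk and that $\int\ell\,dx=\int_\Sigma|\nu_3|$ passes to varifold limits. By P1, if $\omega(p,\cdot)\le\delta$ on $[s,s']$, then $Z(p,s)$ and $Z(p,s')$ are admissible and have the same chords over $D(p,s)$. Chords are always taken in these cylinders.

\begin{lemma}\label{tilt}
Let $M_n$ be copies of $M$ with $\omega(0,1)\le\delta$ that converge to a singular element $\Sigma\notin\cK$, both of whose planes contain the origin. Then $v$ converges in measure on $D(1)$ to a positive constant.
\end{lemma}

\begin{proof}
Let $p_1,p_2$ be the slopes of the planes. By Proposition~\ref{angle}, $p_1\ne-p_2$, so $F(p_1)+F(p_2)\ne0$. If $p_1\ne p_2$, the convergence is smooth off a line and we are done. If $p_1=p_2$, varifold convergence shows that $\sum_jT(\nabla u_j)-\ell\,T(p_1)$ and $\sum_j|F(\nabla u_j)-F(p_1)|$ tend to zero in $L^1$, and that $\ell\to2$ as distributions. By \eqref{stress} and Lemma~\ref{const}, $\ell\to2$ in measure. Hence $v\to2|F(p_1)|$ in measure.
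\end{proof}

\begin{lemma}\label{bigraph}
Let $\Sigma\in\cM$ be smooth and non-flat. Suppose that $R_n\to\infty$, that $\omega(0,R_n)\le\delta$, and that $v=0$ in each $Z(0,R_n)$. Then, after a vertical translation,
\[
W=\{(x,z): x\in\Omega,\ |z|<u(x)\},\qquad \nu_3>0\ \text{ on }\Sigma\cap\{z>0\}.
\]
Moreover, $\R^2-\Omega$ is a nonempty, locally finite, disjoint union of smooth closed Jordan domains, which we call \emph{holes}.
\end{lemma}

\begin{proof}
The midpoint of each chord lies in a horizontal plane of symmetry. Two such planes would make $W$ vertically periodic, contrary to P1. So all midpoints lie in one plane, say $\{z=0\}$, and almost every vertical line contains at most one chord. Hence $\nu_3\ge0$ on $\Sigma\cap\{z>0\}$, and the strong maximum principle makes this Jacobi field positive. Thus $\Sigma\cap\{z>0\}$ is a graph over $\Omega=W\cap\{z=0\}$, and $\Sigma$ meets $\{z=0\}$ orthogonally along $\partial\Omega$. Since $\Sigma$ is connected, $\Omega$ is connected and $\partial\Omega\neq\emptyset$.

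It remains to show that each component of $\partial\Omega$ is compact. After a rotation, a subsequence of $\Sigma/R_n$ converges to $\cC$. Passing to the limit in the identity $2\int_{\partial\Omega}\phi=\int_\Sigma|z|\Delta\phi$, we see that the length measure of $\partial\Omega/R_n$ converges to $2\sin\theta$ times that of the $x_2$-axis. If $\theta=0$, this excludes a noncompact component.

If $\theta>0$, a noncompact component stays close to the axis after rescaling. So it crosses all the segments $\{|x_1|\le R_n,\ x_2=t\}$ for $t$ in one of the intervals $\pm[R_n,2R_n]$. These segments have both ends in $\Omega$, so almost all of them meet $\partial\Omega$ at least twice. This gives $2\le2\sin\theta$, which is false.
\end{proof}

\begin{lemma}\label{local}
There is $K>12$ such that the following holds. Let $p$ be a steep point of a copy $\Sigma$ of $M$. Suppose that $\omega(p,r)=\delta$ and that $\omega(p,\cdot)\le\delta$ on $[r,Kr]$. Then:
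\begin{enumerate}[1.]
\item The midpoints of any two chords over $D(p,12r)$ differ in height by at most $\frac Kr\int_{D(p,Kr)}v$.
\item $\int_{\Sigma\cap\B(p,r)}(1-\nu_3^2)\ge r^2/K$.
\item If $v=0$ on $D(p,r)$, then $\int_{B_\Sigma(p,r)}\langle\nu,e\rangle^2\ge r^2/K$ for every unit vector $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $M_n$ are counterexamples with $K=n$, $p=0$ and $r=1$, converging to $\Sigma_\infty$. By P1, the chords over each fixed disk stay at bounded height.

Suppose first that $\Sigma_\infty$ is a union of planes. By P3 the convergence cannot be smooth at the steep point $0$, so both planes contain the origin. Also $\Sigma_\infty\notin\cK$, since $\omega(0,1)=\delta$. By Lemma~\ref{tilt}, $\int_{D(1)}v$ is bounded below. So for large $n$, item~1 holds and item~3 is vacuous. Item~2 holds because the planes are not both horizontal.

Hence $\Sigma_\infty$ is smooth and non-flat, and the convergence is smooth. Items~2 and~3 then hold for large $n$, and so does item~1 unless $v\equiv0$ on $\Sigma_\infty$. In that case Lemma~\ref{bigraph} applies to $\Sigma_\infty$, so there is a compact annulus $\mathcal A\subset\Omega$ surrounding $D(12)$. Over $\mathcal A$, the surface $M_n$ consists of two graphs with bounded slopes. By Fubini's theorem there is a Jordan curve $\sigma\subset\mathcal A$ surrounding $D(12)$ on which the oscillation of $c$ is at most $C\int_{\mathcal A}v$.

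Let $t>\max_\sigma c$. Apply Lemma~\ref{mid} with $f(c)=\max(c-t,0)$ and with $\phi$ equal to $1$ inside $\sigma$ and cut off where $c<t$. By \eqref{coerc}, $V=0$ for all chords inside $\sigma$ with $c>t$. If such a chord existed, $M_n$ would be symmetric about a horizontal plane at a bounded height greater than $t$. This would produce a second chord over the points of $\sigma$. So $c\le\max_\sigma c$ inside $\sigma$, and likewise $c\ge\min_\sigma c$. Thus item~1 holds for large $n$, a contradiction.
\end{proof}

\subsection{Finding the planes of symmetry.}

For a copy of $M$ with $\omega(0,1)\le\delta$, and for $r\le1$, let $E(r)=\int_{D(r)}v^2$. Since $v^2\le2\ell$, we have $E(1)\le C$. Let $A_\theta$ be the positive definite matrix $DF(\tan\theta,0)$.

\begin{proposition}\label{harm}
Let $M_n\to\cC$ be copies of $M$ with $E_n(1)>0$. After passing to a subsequence, there is a solution of $\Div(A_\theta\nabla h)=0$ on $D(\frac12)$, with $\int|\nabla h|^2\le C$, such that $E_n(1)^{-1/2}\sum V\to2A_\theta\nabla h$ as distributions and, for $r\le\frac18$,
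\begin{equation}\label{two}
\frac1C\int_{D(r)}|\nabla h|^2\le\liminf\frac{E_n(r)}{E_n(1)}\le\limsup\frac{E_n(r)}{E_n(1)}\le C\int_{D(2r)}|\nabla h|^2 .
\end{equation}
The constant $C$ depends only on $M$.
\end{proposition}

\begin{proof}
Write $E=E_n(1)$. Let $S$ be the set of steep points of $M_n\cap Z(0,1)$ over $\ov D(\frac34)$. These points approach the set where $\cC$ has density two. So for fixed $s$, $\omega(p,s)\to0$ uniformly in $p\in S$. On the other hand, $\omega(p,s)>\delta$ for small $s$, by P3. Let $r(p)$ be the largest $s\le2$ with $\omega(p,s)=\delta$. Then $\bar r=\sup_S r(p)\to0$, and Lemma~\ref{local} applies to $(p,r(p))$.

Call $x\in\ov D(\frac12)$ \emph{good} if exactly two points of $M_n\cap Z(0,1)$ lie over it and neither is steep. We claim that $x$ is good if it lies in none of the disks $D(p,r(p))$. Let $t=|x-x_p|$ be the distance from $x$ to the projection of $S$. If $t<\frac18$, apply P2 at $(p,t)$, noting that $t\ge r(p)$. Otherwise the argument for P2 applies on $D(x,\frac1{16})$, since $M_n\to\cC$.

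The points that are not good form a compact set. By Vitali's lemma there are finitely many disjoint disks $D_i=D(p_i,r_i)$, with $r_i=r(p_i)$ and $r_1\ge r_2\ge\dots$, such that the disks $3D_i$ cover it. Let $Y=\bigcup4D_i$. We have $\sum r_i^2\to0$. If $\theta>0$, this holds because the disks approach a line. If $\theta=0$, it follows from item~2 of Lemma~\ref{local}. By P1 and the area bound, $\int_{4D_i}\ell\le Cr_i^2$. Thus
\begin{equation}\label{Y}
\int_Y(1+\ell)\to0 .
\end{equation}

Let $o_i$ be the oscillation of $c$ among all chords over $12D_i$. By item~1 of Lemma~\ref{local}, at each point of $D_i$ the number $o_i/r_i$ is at most $C$ times the Hardy--Littlewood maximal function of $v\mathbf 1_{D(1)}$. Hence $\sum o_i^2\le CE$. By Lemma~\ref{boj}, the function $g=\sum_i(o_i/r_i)\mathbf 1_{4D_i}$ satisfies $\int g^2\le CE$.

We now replace $c$ by a single-valued function. Let $t_i$ be the value of $c$ for some chord over $D_i$. Let $\chi_i$ be a cutoff function supported in $4D_i$, equal to $1$ on $3D_i$, with $|\nabla\chi_i|\le C/r_i$. On $D(\frac12)$ define the smooth function
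\[
\tilde c=\sum_it_i\chi_i\prod_{j<i}(1-\chi_j)+c\prod_j(1-\chi_j).
\]
The last term vanishes near every point that is not good. If $4D_j$ meets $4D_i$ and $j\ge i$, then $D_j\subset12D_i$. It follows that the derivative of this expression with respect to the variable $\chi_i$ is at most $o_i$ in absolute value on $4D_i$. So $|\nabla\tilde c|\le C(v+g)$.

Let $t$ be the mean of $\tilde c$. A subsequence of $(\tilde c-t)/\sqrt E$ converges weakly in $H^1$ and strongly in $L^2$ to a function $h$, and $\int|\nabla h|^2\le C$.

Off $Y$ we have $c=\tilde c$ and $V=2A_n\nabla\tilde c$, where $A_n$ is the average of $DF$ on the segment from $-\nabla b$ to $\nabla a$. The matrices $A_n$ are bounded and converge in measure to $A_\theta$. So $V\mathbf 1_{Y^c}/\sqrt E\to2A_\theta\nabla h$ weakly in $L^2$, which gives the first inequality in \eqref{two}. By \eqref{Y} and the Cauchy--Schwarz inequality, $\int_Y\sum|V|=o(\sqrt E)$. This proves the convergence of $\sum V/\sqrt E$, and \eqref{cacc} gives the equation for $h$.

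For $x\in D_i\cap D(\frac12)$, let $j\le i$ be the first index with $x\in4D_j$. Both $t_i$ and $\tilde c(x)$ are convex combinations of values of $c$ over $12D_j$. So $|t_i-\tilde c(x)|\le o_j\le\bar rg(x)$. Summing over those $i$ for which $4D_i$ meets $D(\frac14)$,
\[
\int_{Y\cap D(1/4)}\sum|c-t|^2\le C\sum_ir_i^2\big(|t_i-t|^2+o_i^2\big)\le C\int_{Y\cap D(1/2)}|\tilde c-t|^2+C\bar r^2E=o(E).
\]
The last inequality in \eqref{two} now follows from \eqref{cacc}, \eqref{Y} and the Poincar\'e inequality. Here \eqref{cacc} is applied with the constant $t+\sqrt E\,\bar h$, where $\bar h$ is the mean of $h$ on $D(2r)$.
\end{proof}

Fix a nonzero radial function $\phi_0\ge0$ in $C_c^\infty(D(1))$.

\begin{corollary}\label{three}
There are $\lambda\in(0,\frac18)$ and $\delta_1\in(0,\delta)$ such that every copy of $M$ with $\omega(0,1)\le\delta_1$ satisfies $E(\lambda)\le\lambda^3E(1)$, provided that
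\[
{\rm(a)}\ \ \int\phi_0(x/\lambda)\sum V\,dx=0,\qquad\text{or}\qquad{\rm(b)}\ \ E(\lambda^2)\le\lambda^3E(\lambda).
\]
\end{corollary}

\begin{proof}
Fix a small $\lambda$, and suppose that no $\delta_1$ works. Proposition~\ref{harm} gives a function $h$ with $|D^2h|\le C$ on $D(\frac14)$ and
\[
\lambda^3\le\limsup E_n(\lambda)/E_n(1)\le C\lambda^2\big(|\nabla h(0)|^2+\lambda^2\big).
\]
So $|\nabla h(0)|^2\ge\lambda/C$. In case (a), a weighted mean of $\nabla h$ on $D(\lambda)$ vanishes, and so $|\nabla h(0)|\le C\lambda$. In case (b), \eqref{two} gives $\lambda^4|\nabla h(0)|^2\le C\lambda^5|\nabla h(0)|^2$. Both are impossible if $\lambda$ is small.
\end{proof}

\begin{proposition}\label{symm}
If $M/R_n\to\cC$ for some $R_n\to\infty$, then $M$ satisfies the conclusions of Lemma~\ref{bigraph}.
\end{proposition}

\begin{proof}
For a unit vector $e$ near $e_3$, compute the integral in (a) for $M/R_n$, with $e$ as the vertical direction. Up to sign it is
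\[
b_n(e)=\int\phi_0(X^{\perp}/\lambda)\langle\nu,e\rangle\,\nu^{\perp},
\]
where $\perp$ denotes projection to $e^\perp$ and the integral is over the part of $M/R_n$ in the cylinder. So $b_n$ is a continuous vector field on a neighborhood of $e_3$ in $\Sp$. It converges uniformly to the corresponding field $b$ of $\cC$.

Tilting $e_3$ by a small vector $(\ve_1,\ve_2)$ changes the slopes of both planes of $\cC$ by $-(\ve_1\sec^2\theta,\ve_2)$, to first order. Hence $e_3$ is a nondegenerate zero of $b$, and $b_n$ has a zero $e^n$ with $e^n\to e_3$.

For each $n$, take $e^n$ as the vertical direction in the definitions of $\omega$ and of $E(R)=\int_{D(R)}v^2$ for $M$. Put $S_k=\lambda^{-k}R_n$. Since blow-downs of $M$ are cones, the oscillation of $\omega(0,\cdot)$ on $[S_{k-1},S_k]$ tends to zero as $n\to\infty$, uniformly in $k\ge0$. Let $k_n\le\infty$ be the first $k\geq 0$ with $\omega(0,S_k)\ge\delta_1/2$; then $k_n\to\infty$. Using case (a) of Corollary~\ref{three} once and then case (b) repeatedly,
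\[
E(S_{k-1})\le\lambda^3E(S_k)\quad\text{and}\quad E(S_k)\le CS_k^2\qquad\text{for all integers }0\le k\le k_n .
\]

Suppose that $k_n<\infty$ along a subsequence. After rotating $e^n$ to $e_3$, the surfaces $M/S_{k_n}$ subconverge to a cone at distance $\delta_1/2$ from $\cK$. For each fixed $j$ they satisfy $E(\lambda^j)\le C\lambda^{3j}$. But Lemma~\ref{tilt} gives $\liminf E(\lambda^j)\ge c_0\lambda^{2j}$, with $c_0>0$ independent of $j$. This is a contradiction.

So $k_n=\infty$ for large $n$, and $E(R_n)\le C\lambda^{3k}S_k^2\to0$ as $k\to\infty$. Thus $v=0$ in $Z(0,R_n)$, and $M$ has a plane of symmetry normal to $e^n$. Then $\cC$ is symmetric about $(e^n)^\perp$, which forces $e^n=e_3$ for large $n$. Now Lemma~\ref{bigraph} applies.
\end{proof}

\subsection{The case of two distinct planes.}

\begin{proposition}\label{Sch}
If $\theta>0$, then $M$ is a Scherk surface.
\end{proposition}

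\begin{proof}
Choose coordinates and $R_n\to\infty$ with $M/R_n\to\cC$. Proposition~\ref{symm} applies to $W$. It also applies to the other component of $\R^3-M$, with angle $\frac\pi2-\theta$ and vertical direction $e_1$. After a translation, $M$ is symmetric about $\{z=0\}$ and $\{x_1=0\}$, with $\nu_3>0$ where $z>0$ and $\nu_1<0$ where $x_1>0$. Let $Q=M\cap\{x_1>0,\ z>0\}$. Its boundary is smooth except at the isolated points where $M$ meets the $x_2$-axis, which we call \emph{corners}.

\smallskip
\noindent\emph{Step 1: A conformal coordinate.}
Fix $t$. The slice $Q\cap\{x_2=t\}$ is nonempty because $M/R_n\to\cC$. It is a regular curve along which $x_1$ and $z$ both increase, so $x_1+z\to\infty$ on each of its components. A segment in the quadrant with direction $(-1,0,1)$ leaves $W$ whenever it meets $M$, so it meets $M$ at most once. The same is true of the broken line bounding the quadrant. Hence the slice is a single curve, and it starts at the only point of $\partial Q\cap\{x_2=t\}$. In particular, $Q$ is simply connected and $\partial Q$ is connected.

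By symmetry, $x_2$ has zero normal derivative along $\partial Q$. So it has a harmonic conjugate $\eta$ that vanishes on $\partial Q$ and increases along the slices. On each slice $\eta\to\infty$, since $|\nabla x_2|\to1$ at the scales $R_n$. Thus $\zeta=x_2+i\eta$ maps $Q$ conformally onto the upper half-plane, and extends to a homeomorphism of the closures. We write $\partial=\partial/\partial\zeta$ and take gradients in this coordinate.

Conformality gives $(\partial x_1)^2+(\partial z)^2=(\partial\eta)^2$. So there is a nonconstant holomorphic function $\gamma$ with
\[
\partial x_1=\cos\gamma\,\partial\eta,\qquad\partial z=\sin\gamma\,\partial\eta .
\]
The derivatives $\partial_\eta x_1=\operatorname{Re}\cos\gamma$ and $\partial_\eta z=\operatorname{Re}\sin\gamma$ are positive. So we may take $\gamma$ with values in the strip $\mathcal S=\{0<\operatorname{Re}\gamma<\frac\pi2\}$. Away from the corners, $\gamma$ extends to the boundary. There $\operatorname{Re}\gamma=0$ where $x_1=0$, and $\operatorname{Re}\gamma=\frac\pi2$ where $z=0$.

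\smallskip
\noindent\emph{Step 2: Two bounded harmonic functions.}
On the slice $x_2=0$ and at the scales $R_n$, we have $\partial_\eta(x_1,z)\to(\cos\theta,\sin\theta)$. By the Herglotz representation, the harmonic functions $x_1-\eta\cos\theta$ and $z-\eta\sin\theta$ are nonnegative, and they are $o(\eta)$ on this slice. Therefore
\[
f=x_1\cos\theta+z\sin\theta-\eta,\qquad g=z\cos\theta-x_1\sin\theta
\]
satisfy $f>0$ and $|g|\le Cf$. Harnack's inequality gives $|\nabla g|\le Cf/\eta$. Moreover,
\begin{equation}\label{dil}
\partial g=\sin(\gamma-\theta)\,\partial\eta,\qquad\partial f=-\tau\,\partial g,\qquad\text{where }\tau=\tan\frac{\gamma-\theta}2 .
\end{equation}

Since $\operatorname{Re}\cos(\gamma-\theta)>0$, we have $|\tau|\le|\sin(\gamma-\theta)|=|\nabla g|$. So $|\nabla f|\le|\nabla g|^2$, and hence $|\nabla(1/f)|\le C/\eta^2$. It follows that $|1/f-L|\le C/\eta$ for some constant $L\ge0$. As $f=o(\eta)$ on a slice, $L>0$. So for $\eta$ at least some $\eta_0$, the function $f$ is bounded and $|\gamma-\theta|\le C/\eta$. By Cauchy's estimate, $|\gamma'|\le C/\eta^2$ for $\eta\ge2\eta_0$.

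The Schwarz--Pick lemma gives $|\gamma'|\le1/(2\eta)$ everywhere. Thus
\begin{equation}\label{im}
|\operatorname{Im}\gamma|\le C+\tfrac12\log(\eta_0/\eta),\qquad|\nabla f|+|\nabla g|\le C\eta^{-1/2}\qquad\text{for }\eta\le\eta_0 .
\end{equation}
So $f$ and $g$ are bounded and uniformly continuous on the closed half-plane.

\smallskip
\noindent\emph{Step 3: The model.}
On $\ov{\mathcal S}$ define
\[
a=-\log\Big|\tan\frac{\gamma-\theta}2\Big|,\qquad b=-\log\Big|\tan\frac{\gamma+\theta}2\Big|,\qquad h=\frac{\sin(\gamma-\theta)}{\sin(\gamma+\theta)},
\]
and let $\hat x_1=(a-b)\cos\theta$, $\hat z=(a+b)\sin\theta$ and $\hat\eta=-\log|h|$. Differentiation gives $\partial\hat x_1=\cos\gamma\,\partial\hat\eta$ and $\partial\hat z=\sin\gamma\,\partial\hat\eta$. On $\operatorname{Re}\gamma=0$ we have $\hat x_1=\hat\eta=0<\hat z$. On $\operatorname{Re}\gamma=\frac\pi2$ we have $\hat z=\hat\eta=0<\hat x_1$.

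Form $\hat f,\hat g$ from these functions as in Step~2. The singularities at $\gamma=\theta$ cancel:
\[
\hat f=\log\left|\frac{1+\cos(\gamma-\theta)}{\sin(\gamma+\theta)}\right|-b\cos2\theta,\qquad\hat g=b\sin2\theta .
\]
Both are harmonic on $\ov{\mathcal S}$ and tend to zero at its two ends. By the maximum principle $\hat f>0$, and $\rho=\hat g/\hat f$ is bounded. It equals $\cot\theta$ on $\operatorname{Re}\gamma=0$ and $-\tan\theta$ on $\operatorname{Re}\gamma=\frac\pi2$.

\smallskip
\noindent\emph{Step 4: A maximum principle.}
Regard $\hat f,\hat g,\rho$ as functions of $\zeta$ by composing with $\gamma$. Then $\partial\hat f=-\tau\,\partial\hat g$. Put
\[
\mu=g-\rho f,\qquad k=f/\hat f,\qquad w=\partial g-k\,\partial\hat g .
\]
Direct computation gives
\begin{equation}\label{mu}
\partial\mu=(1+\tau\rho)w,\qquad\hat f\,\partial k=-\tau w,\qquad\hat f\,\partial\rho=(1+\tau\rho)\partial\hat g,\qquad\Delta\mu=-2\hat f\langle\nabla\rho,\nabla k\rangle .
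\end{equation}
Hence $|\Delta\mu|\le2|\nabla\log\hat f|\,|\nabla\mu|$. So $\Delta\mu=\langle B,\nabla\mu\rangle$ for a vector field $B$ with $|B|\le2|\nabla\log\hat f|$. By Harnack's inequality $|B|\le2/\eta$, and by Step~2, $|B|\le C/\eta^2$ for large $\eta$.

The function $\mu$ is bounded, and it vanishes on the boundary away from the corners. We claim that $\mu\to0$ uniformly as $\eta\to0$. Suppose that $|\mu(y_n+i\eta_n)|\ge\ve$ with $\eta_n\to0$. Since $|\mu|\le Cf$ and $f$ is uniformly continuous, $f>0$ on a boundary interval of fixed length about $y_n$. This interval contains no corner, so $\operatorname{Re}\gamma$ is constant on it. By reflection and \eqref{im}, $\gamma$ and $\gamma'$ are uniformly bounded near $y_n$. Hence $\mu(y_n+i\eta_n)-\mu(y_n)\to0$, a contradiction.

Given $\ve>0$, choose $\eta_1$ with $|\mu|\le\ve$ for $\eta\le\eta_1$. For $\eta\ge\eta_1$ we have $|B|\le C_1/\eta^2$. So $\varphi(\eta)=\int_{\eta_1}^\eta e^{C_1/s}ds$ is a supersolution there, and $\varphi\to\infty$. The maximum principle for bounded functions on the strip $\eta_1\le\eta\le\eta_2$ gives
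\[
|\mu|\le\ve+\sup|\mu|\cdot\varphi(\eta)/\varphi(\eta_2).
\]
Letting $\eta_2\to\infty$ and then $\ve\to0$, we get $\mu\equiv0$.

For large $\eta$ we have $1+\tau\rho\ne0$. By \eqref{mu}, $w=0$ and $k$ is constant there. After scaling $M$, we have $f=\hat f$ and $g=\hat g$ on all of $Q$. Then \eqref{dil} gives $\partial\eta=\partial\hat\eta$. As $|h|=1$ on the boundary, $h\circ\gamma=e^{i\zeta}$ after a translation in $x_2$. Thus $\eta=\hat\eta$, $x_1=\hat x_1$ and $z=\hat z$.

Finally, $\cosh a=\cosh(\operatorname{Im}\gamma)/|\sin(\gamma-\theta)|$ and $\sinh a=\cos(\operatorname{Re}\gamma-\theta)/|\sin(\gamma-\theta)|$, and similarly for $b$. These formulas give
\[
\cos^2\theta\cosh(a-b)-\sin^2\theta\cosh(a+b)=\operatorname{Re}\frac h{|h|}=\cos x_2 .
\]
This is \eqref{scherk}.
\end{proof}

\subsection{The case of a double plane.}\label{double}

\begin{proposition}\label{Cat}
If $\theta=0$, then $M$ is a catenoid.
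\end{proposition}

\begin{proof}
By Proposition~\ref{symm} we may assume that $M$ is the closure of the graphs of $\pm u$ over a domain $\Omega$ as in Lemma~\ref{bigraph}. Place the origin in the interior of a hole. By symmetry, each tangent cone at infinity is a horizontal or a vertical double plane. These cones form a connected set and one of them is horizontal, so all are. Thus $u=o(|x|)$.

We first change coordinates by Lewy's transformation; see~\cite{os,tr}. By \eqref{stress} there is a convex function $U$ on $\R^2$, vanishing near the origin, with
\[
D^2U=\frac{I+\nabla u\otimes\nabla u}{\sqrt{1+|\nabla u|^2}}\ \text{ on }\Omega,\qquad D^2U=0\ \text{ on the holes}.
\]
On $M^+=M\cap\{z\ge0\}$, the components of $\nabla U$ are harmonic conjugates of the horizontal coordinates, up to order and sign. So they are smooth up to $\partial M^+$. The map $\Lambda(x)=x+\nabla U(x)$ is a homeomorphism onto $\C$ and is a translation on each hole. It induces a conformal coordinate $\xi$ on $M^+$ that stretches lengths by the factor $1+\nu_3$. Since $U$ is convex and $\int_{D(r)}\Delta U\le Cr^2$, we have $|x|\le|\Lambda(x)|\le C|x|$.

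From now on we regard $u$ as a function of $\xi$. We extend it by zero to the images $K_j$ of the holes, and let $K=\bigcup K_j$. Then $u=o(|\xi|)$. Off $K$, it is harmonic and $\nabla u=-(\nu_1,\nu_2)/(1+\nu_3)$. So $|\nabla u|=1$ on $\partial K$, and $\Delta u=2\pi\mu$, where $2\pi\mu$ is the length measure of $\partial K$.

Let $q=(2\partial u)^2$. Along $\partial K$ we have $q\,d\xi=-d\bar\xi$. By Stokes' theorem,
\begin{equation}\label{hopf}
\int_\C q\,\db Y=-\int_K\partial Y\qquad\text{for all }Y\in C_c^\infty(\C).
\end{equation}
This identity implies Weiss's monotonicity formula~\cite{we}. With $H(r)=r^{-3}\int_{\partial D(r)}u^2$, it says that
\[
\Phi(r)=\frac r2H'(r)-\frac{|K\cap D(r)|}{r^2}\qquad\text{satisfies}\qquad\Phi'(r)=\frac2{r^2}\int_{\partial D(r)}\Big(u_r-\frac ur\Big)^2 .
\]

Let $m(r)=\mu(\ov D(r))$ and $\rho_j=\mu(\partial K_j)$. By Jensen's formula, the mean of $u$ on $\partial D(r)$ is $N(r)=\int_0^rm(s)\,ds/s$. So $\sup_{D(r)}u\le3N(2r)$ and $m(r)\le N(3r)=o(r)$.

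For large $r$, a hole $K_j$ that meets $D(r)$ therefore lies in $D(2r)$, and its diameter is at most $\pi\rho_j=o(r)$. Jensen's formula at a point of $K_j$ gives $\rho_j\log(r/\pi\rho_j)\le3N(6r)$. Hence $\rho_j=o(N(6r))$, uniformly in $j$. By the isoperimetric inequality $|K_j|\le\pi\rho_j^2$, and so
\begin{equation}\label{holes}
|K\cap D(r)|=o\big(N(6r)^2\big).
\end{equation}
Since also $H(r)\to0$, the function $\Phi$ increases to $0$.

\begin{claim}\label{tail}
There is $c_1>0$ such that $\int_{K-D(R)}|\xi|^{-2}\le-C\,\Phi(c_1R)$ for all large $R$.
\end{claim}

\begin{proof}
For a steep point $p\in M^+$, let $r(p)$ be the largest $s$ with $\omega(p,s)=\delta$. Since $M/R\to\cC$, it exists and $r(p)=o(|p|)$. By P2, the disks $D(p,r(p))$ cover the holes. Given a compact subset of $\Lambda^{-1}(K-D(R))$, choose finitely many disjoint disks $D_i=D(p_i,r(p_i))$ that meet it and such that the disks $3D_i$ cover it. Put $\xi_i=\xi(p_i)$. The part of $K$ in $\Lambda(3D_i)$ contributes at most $Cr(p_i)^2/|\xi_i|^2$ to the integral.

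Let $G_i$ be the image under $\xi$ of $B_M(p_i,r(p_i))$, with its lower part reflected into $M^+$. These sets are disjoint, and $G_i\subset D(\xi_i,2r(p_i))\subset\C-D(c_1R)$. On $G_i$ we have $u_r-u/|\xi|=\langle\nabla u,\xi_i/|\xi_i|\rangle+o(1)$. By item~3 of Lemma~\ref{local},
\[
\int_{G_i}\big(u_r-u/|\xi|\big)^2\ge r(p_i)^2/C .
\]
Divide by $|\xi_i|^2$, sum over $i$ and use the formula for $\Phi'$.
\end{proof}

\begin{claim}\label{order}
For every $\ve>0$, $m(r)=O(r^\ve)$.
\end{claim}

\begin{proof}
Otherwise $N$ has order $\lambda\in(0,1]$. Take $R_n$ from Lemma~\ref{polya}, and put $\sigma_n=N(R_n)/R_n$ and $u_n(\xi)=u(R_n\xi)/N(R_n)$. The functions $u_n$ are nonnegative, subharmonic and locally bounded, hence bounded in $H^1_{\rm loc}$. A subsequence converges in $L^2_{\rm loc}$ and in $W^{1,1}_{\rm loc}$ to a subharmonic function $u_\infty\ge0$. Its mean on $\partial D(t)$ is at most $t^\lambda$, with equality for $t=1$.

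By \eqref{hopf}, \eqref{holes} and Lemma~\ref{const}, the function $(2\partial u_\infty)^2$ is entire and is the distributional limit of $(2\partial u_n)^2$. Since $\int_{D(t)}|\nabla u_\infty|^2\le Ct^{2\lambda}$, it is a constant $q_0$. As $u_\infty$ is not constant, $q_0\ne0$. So $\nabla u_\infty=\pm e$ almost everywhere, for a fixed vector $e$. Then $u_\infty$ is a convex function of $\langle e,\xi\rangle$ with minimum $0$ at the origin, that is, $u_\infty=|\langle e,\xi\rangle|$.

For this function $H$ is constant. Together with \eqref{holes}, this shows that $\sigma_n^{-2}\Phi(tR_n)\to0$ as a distribution in $t>0$. By monotonicity the same holds for each fixed $t$. Claim~\ref{tail} now gives $\int_{K-D(R_n)}|\xi|^{-2}=o(\sigma_n^2)$.

Let $\phi$ be a smooth radial function supported in $\{1<|\xi|<2\}$ with $\int\phi=1$. Put $\phi_R=R^{-2}\phi(\cdot/R)$ and $G(t)=\int_{D(t)}\phi$. For $R'>R$, the function $Y=\big(G(|\xi|/R)-G(|\xi|/R')\big)/(\pi\xi)$ has compact support and vanishes on $D(R)$. It satisfies $\db Y=\phi_R-\phi_{R'}$ and $|\partial Y|\le C|\xi|^{-2}$. Since $\int_{D(r)}|\nabla u|^2=o(r^2)$, letting $R'\to\infty$ in \eqref{hopf} gives
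\[
\Big|\int q\,\phi_R\Big|\le C\int_{K-D(R)}|\xi|^{-2}.
\]
For $R=R_n$, the left side is $(|q_0|+o(1))\sigma_n^2$ and the right side is $o(\sigma_n^2)$. This is a contradiction.
\end{proof}

By Claim~\ref{order} and Hadamard's representation of subharmonic functions of order less than one~\cite{hk},
\begin{equation}\label{had}
u(\xi)=\int\log|1-\xi/w|\,d\mu(w).
\end{equation}
Let $S_n$ maximize $m(r)r^{-1/n}$ on $[n,\infty)$, and now put $R_n=nS_n$ and $m_n=m(R_n)$. Then $m(tR_n)/m_n\to1$ for each $t>0$, and $m(tR_n)\le2\sqrt t\,m_n$ for $t\ge1$ and $n\ge2$.

By \eqref{had}, the functions $u_n(\xi)=u(R_n\xi)/m_n$ satisfy $2\partial u_n\to1/\xi$ in $L^1_{\rm loc}$. For fixed $t>1$, the holes that meet $\{R_n/t\le|\xi|\le tR_n\}$ have $\sum\rho_j=o(m_n)$, so their total area is $o(m_n^2)$. By Lemma~\ref{const}, $(2\partial u_n)^2\to\xi^{-2}$ as distributions on $\C-\{0\}$.

Apply \eqref{hopf} with $Y=\xi\chi(\xi/R_n)$, where $\chi\in C_c^\infty(D(2))$ equals $1$ on $D(1)$. Since $\int\xi^{-1}\db\chi=-\pi$, we obtain
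\begin{equation}\label{poh}
|K\cap D(R_n)|=(\pi+o(1))\,m_n^2 .
\end{equation}
The holes meeting $D(R_n)$ satisfy $|K_j|\le\pi\rho_j^2$ and $\sum\rho_j\le(1+o(1))m_n$. So one of them, $K_{j_n}$, has $\rho_{j_n}=(1+o(1))m_n$.

Suppose that $m_n\to\infty$. Choose $w_n\in\partial K_{j_n}$. Then $|w_n|\to\infty$ and $|w_n|\le2R_n$, and $\rho_{j_n}\le m(2|w_n|)=|w_n|^{o(1)}$. We evaluate \eqref{had} at $w_n$. The curve $\partial K_{j_n}$ contributes at most $-(1-o(1))m_n\log|w_n|$. The rest of $D(2R_n)$ contributes at most $o(m_n)\log|w_n|$, and its complement at most $Cm_n$. So $u(w_n)<0$ for large $n$, which is false.

Thus $\mu$ is finite and $\rho_{j_n}\to\mu(\C)$, so there is only one hole. By \eqref{poh} it gives equality in the isoperimetric inequality, so it is a disk $\ov D(w,\rho)$. By \eqref{had}, $u=\rho\log(|\xi-w|/\rho)$ outside this disk. So $M^+$ has the height function and the Gauss map of half of a catenoid, and $M$ is a catenoid.
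\end{proof}

\subsection{The proof of Theorem~\ref{main}.}

If $M$ is not a plane, then Proposition~\ref{angle} assigns to it an angle $\theta\in[0,\frac\pi2)$. If $\theta>0$, then $M$ is a Scherk surface by Proposition~\ref{Sch}. If $\theta=0$, then $M$ is a catenoid by Proposition~\ref{Cat}. \qed

\section{An application of Theorem~\ref{main}.}

Following~\cite{mt1}, an \emph{$H$-surface} is a connected surface embedded in $\R^3$ with constant mean curvature $H\ge0$. The next theorem is the counterpart, for surfaces of arbitrary topology and small area, of the description of $H$-disks by helicoids that is used in~\cite{mt1}.

\begin{theorem}[Local picture for $H$-surfaces with area ratios below three]
Given $\ve\in(0,1)$, there exists $L>1/\ve$ with the following property. Let $p$ be a point of an $H$-surface $\Sigma$ with $\lambda=|A_\Sigma|(p)>LH$. Suppose that $\Sigma\cap\B(p,L/\lambda)$ is properly embedded and without boundary in this ball, that $|A_\Sigma|\le2\lambda$ on it, and that
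\[
\Area(\Sigma\cap\B(p,r))\le(3-\ve)\pi r^2\qquad\text{for all }r\le L/\lambda .
\]
Then $\lambda(\Sigma-p)\cap\B(1/\ve)$ is a normal graph, with $C^2$ norm less than $\ve$, over a domain in a catenoid or in a Scherk surface.
\end{theorem}

\begin{proof}
Suppose that there are counterexamples with $L=n$, normalized so that $p=0$ and $\lambda=1$. They have locally bounded area and curvature, and their mean curvatures tend to zero. So a subsequence converges smoothly to a properly immersed minimal surface. Its density at infinity, counted with multiplicity, is at most $3-\ve$.

One component of the limit has $|A|=1$ at the origin. By Theorem~\ref{main} it is a catenoid or a Scherk surface, and so it has density $2$ at infinity. Any further component or sheet would add at least $1$. Hence this component is the whole limit, and the convergence has multiplicity one. This contradicts the choice of the sequence.
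\end{proof}

\end{document}
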